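\documentclass[letterpaper,11pt]{article}
\usepackage{fullpage,amsthm,amsmath,amssymb,algorithm,algpseudocode}
\usepackage[unicode]{hyperref}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{Claim}{Claim}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\numberwithin{table}{section}

\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\opt}{\mathrm{opt}}
\newcommand{\cost}{\mathrm{cost}}
\newcommand{\Ent}{\mathrm{Ent}}
\newcommand{\KL}{\mathrm{KL}}
\newcommand{\Cov}{\mathrm{Cov}}

\title{Stochastic Packing Integer Programs with Fewer Queries}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study packing integer programs whose objective coefficients are independent random variables. Each coefficient attains its largest value with probability at least $p$ and becomes known only when queried. Maehara and Yamaguchi gave an adaptive strategy that recovers a $1-\epsilon$ fraction of the LP optimum and a non-adaptive one that recovers half as much. Their number of iterations grows with the weights and, usually, with the size of the instance. We show that $O(k\log(k/\epsilon)/(\epsilon p))$ iterations suffice for arbitrary weights when every variable occurs in at most $k$ linear or matroid constraints.

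We also show that the loss of one half is unavoidable in general, and we remove it in the two main integral cases when the distributions are known. For weighted matching, $O(\log^2(1/\epsilon)/(\epsilon\min\{p,\epsilon\}))$ non-adaptive queries per vertex give a $(1-\epsilon)$-approximation. This improves the best bound even for unweighted graphs, and is optimal up to the logarithmic factor when $p\le\epsilon$. For weighted matroid intersection with independently failing elements and fixed $\epsilon$, we obtain the same ratio with $\mathrm{poly}(1/p)$ queries per unit of rank.
\end{abstract}

\section{Introduction}

\subsection{Problem Formulation}

The \emph{stochastic packing integer programming problem} of Maehara and Yamaguchi~\cite{MY} is
\begin{align}
\text{maximize }\ \tilde c^\top x\qquad\text{subject to }\ Ax\le b,\quad x\in\{0,1\}^m,
\end{align}
where $A\in\mathbb Z_+^{n\times m}$, $b\in\mathbb Z_+^n$, and every unit vector is feasible. The objective is random.
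\begin{itemize}
\item The entries $\tilde c_j$ are independent, and $\tilde c_j$ lies in a given interval $\{c_j^-,\dots,c_j^+\}\subseteq\mathbb Z_+$.
\item For a given $p\in(0,1]$, we have $\Pr[\tilde c_j=c_j^+]\ge p$ for all $j$.
\item A query for $j$ reveals the value of $\tilde c_j$.
\end{itemize}
Let $P=\{x\in[0,1]^m: Ax\le b\}$ and $\opt(c)=\max_{x\in P}c^\top x$. The \emph{omniscient value} is $\tilde\mu=\opt(\tilde c)$. After all queries, the \emph{pessimistic vector} $\underline c$ equals $\tilde c_j$ on the queried entries and $c_j^-$ elsewhere. We want $\opt(\underline c)$ to be close to $\tilde\mu$. Any LP-relative approximation algorithm for the deterministic problem then gives a good integral solution.

A strategy is \emph{non-adaptive} if it chooses all queries before seeing any answer. It has \emph{degree} $T$ if there is $q\in P$ such that each $j$ is queried with probability at most $Tq_j$. In expectation, this allows $T$ queries per vertex for matching, and $T$ queries per unit of rank for matroid problems.

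\subsection{Our Contributions and Technique}

\begin{table}[t]
\centering
\caption{Iterations that suffice for $\opt(\underline c)\ge(1-\epsilon)\tilde\mu$ with probability $1-\epsilon$ under the adaptive strategy, up to constant factors. The middle column assumes $O(1)$ coefficients, and the right column does not. Here $n$ counts vertices, $m$ counts elements, and $d$ is the maximum degree.}
\label{tbl}
\medskip
\begin{tabular}{l|c|c}\hline
Problem & \cite{MY} & This paper\\ \hline
Bipartite Matching & $\log(1/(\epsilon p))/(\epsilon p)$ & $\log(1/\epsilon)/(\epsilon p)$\\
Non-bipartite Matching & $\log(n/\epsilon)/(\epsilon p)$ & $\log(1/\epsilon)/(\epsilon p)$\\
$k$-Hypergraph Matching & $(k\log(k/(\epsilon p))+1/\epsilon)/(\epsilon p)$ & $k\log(k/\epsilon)/(\epsilon p)$\\
$k$-Column Sparse PIP & $(k\log(k/(\epsilon p))+1/\epsilon)/(\epsilon p)$ & $k\log(k/\epsilon)/(\epsilon p)$\\
Matroid Intersection, Matchoid & $\log(m/\epsilon)/(\epsilon p)$ & $\log(1/\epsilon)/(\epsilon p)$\\
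$k$-Matroid Intersection & $k\log m\log(m/\epsilon)/(\epsilon^3p)$ & $k\log(k/\epsilon)/(\epsilon p)$\\
Degree Bounded Matroid & $d\log(n/\epsilon)/(\epsilon^2p)$ & $d\log(d/\epsilon)/(\epsilon p)$\\ \hline
\end{tabular}
\end{table}

\subsubsection*{Contributions}

The main theorems of~\cite{MY} give ratio $1-\epsilon$ adaptively and $(1-\epsilon)/2$ non-adaptively, with probability $1-\delta$, after about $\Delta_c\log(M/\delta)/(\epsilon p)$ iterations. Here $\Delta_c=\max_j(c_j^+-c_j^-)$, and $M$ measures the number of relevant dual solutions. We address both the number of iterations and the factor $1/2$.
\begin{enumerate}
\item If $P$ has \emph{width} $k$ (Definition~\ref{def:width}), the same two strategies need only
\[
O\left(\frac{k\log(k/\epsilon)+\log(1/\delta)}{\epsilon p}\right)
\]
iterations (Theorems~\ref{thm:ad} and~\ref{thm:half}). Table~\ref{tbl} lists the consequences.
\item Without adaptivity, the constant $1/2$ cannot be improved unless the number of queries is exponential in $k$, even if the distributions are known (Theorem~\ref{thm:lower}).
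\item For weighted matching in general graphs, ratio $1-\epsilon$ is attained non-adaptively with
\[
O\left(\log^2\frac1\epsilon\cdot\Big(\frac1{\epsilon p}+\frac1{\epsilon^2}\Big)\right)
\]
queries at every vertex (Theorem~\ref{thm:matching}).
\item For weighted matroid intersection with $\tilde c_j\in\{0,c_j^+\}$, ratio $1-\epsilon$ is attained non-adaptively with degree polynomial in $1/p$ for each fixed $\epsilon$ (Theorem~\ref{thm:mi}).
\end{enumerate}
The last two results use the distributions and hold in expectation, as do the earlier non-adaptive $(1-\epsilon)$-approximations for matching.

Some gaps remain. The third result meets the lower bound $\Omega(1/(\epsilon p))$, up to logarithms, only for $p=O(\epsilon)$. The degree in the fourth is not linear in $1/p$, and we do not settle the non-adaptive ratio for general polytopes of fixed width $k\ge3$. We also do not improve the stable set results of~\cite{MY}.

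\subsubsection*{Technique}

The analysis in~\cite{MY} takes a union bound over a fixed list of dual vectors. We instead let a \emph{learner} reconstruct the final dual solution from the successful queries. Each mistake costs $O(k)$ bits of advice and raises the cost of the learner's solution. A union bound over advice strings therefore does not depend on the size of the instance.

For matching, we first reserve vertex capacity, in expectation only, for the edges that the optimum rarely uses. We then replace the reservation continuously by sampled edges. The loss is controlled by a bound on the pairs of vertices that are hard to expose simultaneously.

For matroid intersection, we construct a near-optimal fractional solution that changes little when one element fails. By subadditivity of entropy, its coordinates rarely exceed a bounded multiple of their means. It then suffices to sample from the means.

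\subsection{Related Work}

Blum et al.~\cite{Blum} introduced stochastic matching with queries. With adaptivity, ratio $1-\epsilon$ was known with $O(\log(1/(\epsilon p))/(\epsilon p))$ rounds for unweighted graphs~\cite{AKL} and with a number of rounds exponential in $1/\epsilon$ for weighted graphs~\cite{BR}. For two matroids, Maehara and Yamaguchi~\cite{MY2} obtained ratio $(1-\epsilon)/2$ in a constant number of adaptive rounds.

For non-adaptive unweighted matching, Behnezhad, Derakhshan, and Hajiaghayi~\cite{BDH} first reached $1-\epsilon$, and Azarmehr et al.~\cite{ABGR} made the degree polynomial in $1/p$. The best bound is the recent $O(1/(\epsilon^2p)+1/\epsilon^3)$ of Behnezhad~\cite{Beh}, who also gave the lower bound $\Omega(1/(\epsilon p))$. Our bound is smaller by a factor of order $1/(\epsilon\log^2(1/\epsilon))$. For weighted graphs, the known results were ratio $1-\epsilon$ with degree at least exponential in $1/p$~\cite{BD} and ratio $0.68$ with degree $O(1/p)$~\cite{DS}.

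Dughmi, Kalayci, and Patel~\cite{DKP} studied non-adaptive strategies of degree $\mathrm{poly}(1/p)$ for general packing problems. They obtained ratio $1-\epsilon$ for one matroid and $(1-\epsilon)/(k+\frac1{k+1})$ for $k$ matroids, which is about $3/7$ for $k=2$.

Several of our tools come from earlier work. Section~\ref{sec:matching} uses the split into crucial and non-crucial edges from~\cite{BFHR} and the constraints on exposure probabilities from~\cite{BDH}. The perturbed vertex prices and the covariance argument of Claim~\ref{cl:cov} are due to Behnezhad~\cite{Beh}. The interpolation is in the spirit of Guerra and Toninelli~\cite{GT}. Indexing learners by their mistakes is an idea from online learning~\cite{Lit,BPS}. In Section~\ref{sec:mi}, the update of the reference vector resembles the Blahut--Arimoto iteration~\cite{Bla}, and the grouping of weights follows Gupta and Peng~\cite{GP}. Kumabe and Yoshida~\cite{KY} used entropy regularization to stabilize bipartite matchings.

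\subsection{Organization}

Section~\ref{sec:general} analyzes the two strategies in terms of width and proves the lower bound. Section~\ref{sec:witness} bounds the width of specific problems. Sections~\ref{sec:matching} and~\ref{sec:mi} give the non-adaptive $(1-\epsilon)$-approximations. We write $z_+=\max\{z,0\}$, $x(S)=\sum_{j\in S}x_j$, and $|x|=\sum_j x_j$.

\section{General Framework}\label{sec:general}

\subsection{Two Strategies}

Both strategies of~\cite{MY} keep an \emph{optimistic vector} $\overline c$, initially $c^+$. In each of $T$ iterations, they compute $x\in P$ maximizing $\overline c^\top x$ and \emph{select} each $j$ independently with probability $x_j$. The \emph{adaptive strategy} queries a selected $j$ at once and sets $\overline c_j=\tilde c_j$. The \emph{non-adaptive strategy} sets $\overline c_j=c_j^-$ and queries all selected elements at the end. Neither strategy needs to know the distributions.

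\subsection{Performance Analysis}

We describe dual solutions by \emph{blocks}. Each block contains some of the elements and has a set of \emph{elementary vectors} in $\R_+^m$, each with a cost. There are two kinds.
\begin{itemize}
\item A \emph{row} is a nonzero $a\in[0,1]^m$. It contains the elements $j$ with $a_j>0$. Its elementary vectors are $ya$ for $y\ge0$, with cost $y$.
\item A \emph{matroid block} is a loopless matroid, with rank function $r$, on a subset of the elements. A vector $u\ge0$ supported on this subset is elementary if $\{u\ge t\}=\{j:u_j\ge t\}$ is a flat for all $t>0$. Its cost is $\int_0^\infty r(\{u\ge t\})\,dt$.
\end{itemize}
Given a finite family of blocks, a \emph{witness} consists of one elementary vector $g^i$ per block. We write $g=\sum_i g^i$ and let $\cost(g)$ be the total cost. The family is \emph{$k$-sparse} if every element lies in at least one and at most $k$ blocks.

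\begin{definition}\label{def:width}
The polytope $P$ has \emph{width} at most $k$ if there is a $k$-sparse family of blocks such that every $c\in\mathbb Z_+^m$ has a witness $g\ge c$ with $\opt(g)=\opt(c)$ and $\cost(g)\le2\,\opt(c)$.
\end{definition}

\begin{theorem}\label{thm:ad}
There is an absolute constant $C$ with the following property. If $P$ has width at most $k$, $\epsilon,\delta\in(0,1/2]$, and
\begin{align}\label{eq:T}
T\ge C\,\frac{k\log(k/\epsilon)+\log(1/\delta)}{\epsilon p},
\end{align}
then the adaptive strategy achieves $\opt(\underline c)\ge(1-\epsilon)\tilde\mu$ with probability at least $1-\delta$.
\end{theorem}

\begin{theorem}\label{thm:half}
Under the same conditions, the non-adaptive strategy achieves $\opt(\underline c)\ge(1-\epsilon)\tilde\mu/2$ with probability at least $1-\delta$.
\end{theorem}

By taking $p$ small in the next theorem, we see that the constant $1/2$ is best possible.

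\begin{theorem}\label{thm:lower}
Fix an integer $1/p\ge2$, and let $k$ tend to infinity through its multiples. There are instances with $k^2$ constraints, width at most $k$, and known distributions on which every non-adaptive strategy with at most $\exp(p^3k/4)$ expected queries satisfies
\[
\E\,\opt(\underline c)\le\Big(\frac{1+p}{2(1-p)}+o(1)\Big)\E\tilde\mu.
\]
\end{theorem}

\subsection{Proofs of Main Theorems}

The following lemma takes the place of the witness covers of~\cite{MY}.

\begin{lemma}\label{lem:learn}
Fix a $k$-sparse family of blocks and $\epsilon,\delta\in(0,1)$, and let $\Gamma=20k(6+\log_2(k/\epsilon))$. Consider a finite sequence of trials. Trial $\ell$ has an element $j_\ell$, a weight $w_\ell\in[0,1]$, and a mass $x_\ell\in[0,1]$, all determined by the past, and it succeeds with conditional probability at least $px_\ell$. With probability at least $1-\delta$, every witness $g$ with $g_{j_\ell}\ge w_\ell$ for all successful $\ell$ satisfies
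\begin{align}\label{eq:learn}
\sum_\ell x_\ell(w_\ell-g_{j_\ell})_+\le2\epsilon\sum_\ell x_\ell w_\ell+\frac{\Gamma\,\cost(g)+4\ln(4/\delta)}{p}.
\end{align}
\end{lemma}

\begin{proof}
Let $u$ be an elementary vector of a block containing $j$. We define how to \emph{raise} $u$ at $j$ by $s>0$. For a row, increase the multiplier by $s/a_j$. For a matroid, replace $\{u\ge t\}$ by the closure of $\{u\ge t\}\cup\{j\}$ for $u_j<t\le u_j+s$; this increases the cost by exactly $s$. In both cases the result is the least elementary vector above $u$ whose $j$-th entry is at least $u_j+s$.

Fix $\theta\in\{1/2,1/4,\dots\}$. A \emph{learner} keeps a witness $u$, initially zero, and has an advice string over an alphabet of size $4^k$. Trial $\ell$ is an \emph{alarm} if $w_\ell\le\theta/\epsilon$ and $w_\ell-u_{j_\ell}>\theta$. After a successful alarm, the learner reads one letter as a distribution of $k$ tokens among the blocks containing $j_\ell$. There are at most $\binom{2k-1}{k}\le4^k$ distributions, so all can be encoded. It then raises each block at $j_\ell$ by $\theta/(2k)$ per token.

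Let $X$ be the total mass of the alarms and $N$ the number of successful alarms. Since $e^{px/2}(1-px/2)\le1$, we have $\E[e^{pX/2}2^{-N}]\le1$ for each fixed advice. Let $Z_\theta$ be the average of $e^{pX/2}2^{-N}$ over uniformly random advice. By Markov's inequality, with probability at least $1-\delta$ we have $Z_\theta\le1/(\delta\theta)$ for all $\theta$. Fix such an outcome and a witness $g$ as in the statement.

Some advice maintains $u^i\le g^i$ in every block. Indeed, at a successful alarm for $j$, the at most $k$ deficits $g^i_j-u^i_j$ sum to more than $\theta$. After rounding them down to multiples of $\theta/(2k)$, there is still room for $k$ tokens. Let $N_\theta$ be the number of letters read under this advice, and let $X_\theta$ be the total mass of the trials with $w_\ell\le\theta/\epsilon$ and $w_\ell-g_{j_\ell}>\theta$. All these trials are alarms, so $Z_\theta\ge4^{-kN_\theta}2^{-N_\theta}e^{pX_\theta/2}$. Thus
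\begin{align}\label{eq:X}
pX_\theta/2\le(2k+1)N_\theta\ln2+\ln(1/(\delta\theta)).
\end{align}

\begin{Claim}
$\sum_\theta\theta N_\theta\le2(6+\log_2(k/\epsilon))\,\cost(g)$.
\end{Claim}
\begin{proof}
We split the cost of each $g^i$ into \emph{parts}. A row has one part, its multiplier. The parts of a matroid block are the entries of $g^i$ on a maximum-weight base, so $r(\{g^i\ge t\})$ is the number of parts that are at least $t$. Define
\[
B(\gamma,\theta)=\mathbf 1[\gamma\ge\theta/(2k)]\int_0^\gamma\min\Big\{1,\frac{\theta}{\epsilon t}\Big\}dt .
\]
Every raise has amount at least $\theta/(2k)$ and leaves the raised entry at most $w_\ell\le\theta/\epsilon$. We show that the total amount in a block is at most the sum of $B(\gamma,\theta)$ over its parts $\gamma$.

In a row, the amount of a raise is the integral of $a_j$ over the values $t$ that the multiplier traverses, and $a_j\le\min\{1,\theta/(\epsilon t)\}$ there. The multiplier never exceeds $\gamma$, and no raise occurs if $\gamma<\theta/(2k)$. In a matroid block, the total amount is the final cost of $u^i$. The set $\{u^i\ge t\}$ is spanned by the elements raised to at least $t$, so this cost is at most
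\[
\int_0^{\theta/\epsilon}r\big(\{g^i\ge\max\{t,\theta/(2k)\}\}\big)dt=\sum_{\gamma\ge\theta/(2k)}\min\{\gamma,\theta/\epsilon\}\le\sum_\gamma B(\gamma,\theta).
\]
The amounts over all blocks add up to $\theta N_\theta/2$. The claim follows from
\[
\sum_\theta B(\gamma,\theta)\le\int_0^\gamma\Big(3+\log_2\frac{2k\gamma}{\epsilon t}\Big)dt\le\gamma\,(6+\log_2(k/\epsilon)).\qedhere
\]
\end{proof}

If $w_\ell>g_{j_\ell}$, choose $\theta$ with $\theta<w_\ell-g_{j_\ell}\le2\theta$. Either $2\theta<2\epsilon w_\ell$, or trial $\ell$ is counted in $X_\theta$. Hence the left side of~\eqref{eq:learn} is at most $2\epsilon\sum_\ell x_\ell w_\ell+\sum_\theta2\theta X_\theta$. Now apply~\eqref{eq:X}, the claim, and the identity $\sum_\theta\theta\ln(1/(\delta\theta))=\ln(4/\delta)$.
\end{proof}

\subsubsection*{Proof of Theorems~\ref{thm:ad} and~\ref{thm:half}}

Let $\overline c^{\,t}$, $x^t$, and $\mu_t$ be the optimistic vector, solution, and value in iteration $t$. The values $\mu_t$ do not increase. We show for both strategies that, with probability at least $1-\delta$,
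\begin{align}\label{eq:goal}
\opt(\underline c)\ge(1-\epsilon)\mu_T.
\end{align}
If $\mu_t>0$ and $j$ was not selected before iteration $t$, we make $(t,j)$ a trial of mass $x^t_j$ and weight $c_j^+/\mu_t$. The weight is at most $1$ because unit vectors are feasible. The trial succeeds if $j$ is selected and $\tilde c_j=c_j^+$. Other pairs $(t,j)$ get mass and weight zero. In the analysis we expose $\tilde c_j$ when $j$ is first selected, so Lemma~\ref{lem:learn} applies to both strategies. We use it with $\epsilon/4$.

Consider an outcome for which the conclusion of the lemma holds. We may assume that $\mu_T>0$ and $\alpha:=\opt(\underline c)/\mu_T\le1$. By scaling, there is a witness $g\ge\underline c/\mu_T$ with $\opt(g)=\alpha$ and $\cost(g)\le2$. Since $\mu_t\ge\mu_T$, it covers the weight of each successful trial. It also satisfies $g_j\ge\overline c^{\,t}_j/\mu_t$ whenever $j$ was selected before iteration $t$. Therefore
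\[
T=\sum_t\frac{(\overline c^{\,t})^\top x^t}{\mu_t}\le\sum_tg^\top x^t+\sum_\ell x_\ell(w_\ell-g_{j_\ell})_+\le\alpha T+\frac{\epsilon T}2+\frac{2\Gamma+4\ln(4/\delta)}p .
\]
Under~\eqref{eq:T}, the last term is at most $\epsilon T/2$, which proves~\eqref{eq:goal}.

For the adaptive strategy, $\mu_T\ge\tilde\mu$, and we are done. For the non-adaptive strategy, $\tilde c\le\underline c+\overline c^{\,T}$. Hence $\tilde\mu\le\opt(\underline c)+\mu_T\le2\,\opt(\underline c)/(1-\epsilon)$. \qed

\subsubsection*{Proof of Theorem~\ref{thm:lower}}

We take a hypergraph matching LP on a set $V$ of $k^2$ vertices; its width is at most $k$ by Lemma~\ref{lem:blocks} below. The hyperedges are all singletons, with $c^+=1$, and all $k$-subsets, with $c^+=pk$. Each has value $c^+$ with probability $p$ and value $c^-=0$ otherwise. Let $S$ be the set of vertices whose singletons have value $1$.

Split $V\setminus S$ into as many disjoint groups of size $(1+p)k$ as possible. Each group contains a $k$-subset of positive value with probability $1-o(1)$. Thus
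\[
\E\tilde\mu\ge pk^2+(1-o(1))\,pk\cdot\frac{(1-p)k}{1+p}=\Big(\frac2{1+p}-o(1)\Big)pk^2 .
\]
Call a $k$-subset \emph{bad} if it has fewer than $(1-p)pk$ vertices in $S$. By the Chernoff bound, a fixed subset is bad with probability at most $\exp(-p^3k/2)$. The dual vector equal to $1/(1-p)$ on $S$ and zero elsewhere covers all hyperedges except the bad ones. Each queried bad subset contributes at most $pk$. The queries are independent of $S$, so $\E\,\opt(\underline c)\le pk^2/(1-p)+pk\exp(-p^3k/4)$. \qed

\section{Constructing Witnesses}\label{sec:witness}

\begin{lemma}\label{lem:blocks}
Suppose that $P$ is defined within $\R_+^m$ by constraints $a^\top x\le1$ with $a\in[0,1]^m$ and by independence polytopes of matroids on subsets of the elements. If every variable occurs in at most $k$ of these constraints and matroids, then $P$ has width at most $k$.
\end{lemma}
\begin{proof}
Take the constraints and matroids as blocks, with feasible regions $P_i$. Group an optimal dual solution by blocks. This gives vectors $g^i\ge0$ with $\sum_ig^i\ge c$ and $\sum_i\max_{x\in P_i}(g^i)^\top x=\opt(c)$. For a row, $g^i$ is a multiple of $a$. For a matroid, the greedy algorithm shows that the maximum equals $\int_0^\infty r(\{g^i\ge t\})dt$. Replacing each level set by its closure makes $g^i$ elementary without changing this value. Then $\opt(c)\le\opt(g)\le\cost(g)=\opt(c)$.
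\end{proof}

\begin{lemma}
The matching polytope of a graph has width at most $3$.
\end{lemma}
\begin{proof}
The blocks are the degree constraints and the graphic matroid. The LP with odd-set constraints has an optimal dual solution $(y,z)$ in which the odd sets $S$ with $z_S>0$ form a laminar family~\cite{CM}. Put $g_{uv}=y_u+y_v+h_{uv}$, where $h_e=\sum_{S\supseteq e}z_S$. Then $g\ge c$, and $\opt(g)=\opt(c)$ by duality.

By laminarity, $\{h\ge t\}$ consists of the edges inside the members of a family of disjoint odd sets, and each $S$ belongs to this family for an interval of $t$ of length $z_S$. So $\{h\ge t\}$ is a flat, and the cost of $h$ is at most $\sum_Sz_S(|S|-1)=2\sum_Sz_S\lfloor|S|/2\rfloor$. Hence $\cost(g)\le2\,\opt(c)$.
\end{proof}

The width is thus at most $2$ for bipartite matching, matroid intersection, and matchoids, and at most $k$ for $k$-hypergraph matching and $k$-matroid intersection. It is at most $k+1$ for $k$-column sparse programs, counting the rows $x_j\le1$, and at most $d+1$ for degree bounded matroids.

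\begin{corollary}
The bounds in the right column of Table~\ref{tbl} hold. With the rounding algorithms used in~\cite[Section~4]{MY}, they give the same integral guarantees as obtained there.
\end{corollary}

\section{Matching without Adaptivity}\label{sec:matching}

Let $(V,E)$ be a simple graph and $P$ its matching polytope, so that $\opt(c)$ is the maximum weight of a matching. Write $w_e=c_e^+$.

\begin{theorem}\label{thm:matching}
Suppose that the distributions are known, and let $\epsilon\in(0,1/2]$. There is a non-adaptive strategy that queries $O(\log^2(1/\epsilon)/(\epsilon\min\{p,\epsilon\}))$ edges at every vertex and achieves $\E\,\opt(\underline c)\ge(1-\epsilon)\E\tilde\mu$.
\end{theorem}

\subsection{The Strategy}

It suffices to prove ratio $1-4\epsilon$ for $\epsilon\le1/8$. Let $M^*$ be a maximum-weight matching for $\tilde c$, and let $q_e=\Pr[e\in M^*]$. The analysis works for any estimates $\hat q_e\in[q_e,q_e+\epsilon/|V|]$. Polynomially many samples of $\tilde c$ provide such estimates with high probability. Set
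\[
x_e=(1-2\epsilon)\hat q_e,\qquad \tau=\frac{\epsilon\min\{p,\epsilon/128\}}{2\ln(1/\epsilon)}.
\]
In Algorithm~\ref{alg}, $r_v$ denotes the sum of $x_e$ over the edges of the current set $N$ at $v$. Note that $\epsilon+r_v\le\epsilon+(1-2\epsilon)(1+\epsilon)<1$.

\begin{algorithm}[h]
\caption{Non-adaptive strategy for matching.}\label{alg}
\begin{algorithmic}[1]
\State Set $N=E$. While some $uv\in N$ has $x_{uv}>\tau(\epsilon+\max\{r_u,r_v\})$, delete it from $N$.
\State Sample each $uv\in N$ independently with probability $\pi_{uv}=x_{uv}/(\tau(\epsilon+\max\{r_u,r_v\}))$.
\State Cancel the sampled edges at every vertex with more than $\lceil6/\tau\rceil$ sampled edges.\label{line:trim}
\State Query $E\setminus N$ and the remaining sampled edges.
\end{algorithmic}
\end{algorithm}

Each deletion at $v$ multiplies $\epsilon+r_v\in[\epsilon,1]$ by at most $1-\tau$. So at most $\ln(1/\epsilon)/\tau$ edges at $v$ are deleted, which gives the stated number of queries. From now on, $N$ and $r_v$ have their final values.

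\subsection{Exposing Two Vertices}

For $c\in\R_+^E$ and prices $\lambda\in\R_+^V$, the \emph{score} of a matching is its weight plus the prices of the vertices it leaves exposed. Let $H(c,\lambda)$ be the maximum score. Let $D_{uv}(c,\lambda)$ be the amount by which this maximum drops if $u$ and $v$ are required to be exposed.

For $t>0$, let $\nu_t(c)$ be the maximum size of a matching among the edges with $c_e>t$. The greedy matching has at least $\nu_t(c)/2$ such edges for every $t$, so
\begin{align}\label{eq:nu}
\int_0^\infty\nu_t(c)\,dt\le2\,\opt(c).
\end{align}

\begin{lemma}\label{lem:pair}
Let $c\in\R_+^E$ have independent entries taking finitely many values, and let $a\in(0,1)^V$. Then $\Phi(\lambda)=\E H(c,\lambda)-a^\top\lambda$ has a minimizer $\lambda$ over $\R_+^V$ such that, for all $t>0$,
\begin{align}\label{eq:pair}
\sum_{\{u,v\}\subseteq V,\ u\ne v}\big(a_ua_v-\Pr[D_{uv}(c,\lambda)\le4t]\big)_+\le16\,\E\nu_t(c).
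\end{align}
\end{lemma}

\begin{proof}
Let $\xi$ be uniform on $[0,\eta]^V$ and put $\Phi_\eta(\lambda)=\E H(c,\lambda+\xi)-a^\top\lambda$. We have $\Phi\le\Phi_\eta\le\Phi+\eta|V|$ and $\Phi(\lambda)\ge\sum_v(1-a_v)\lambda_v$. So minimizers of $\Phi_\eta$ exist and, along a sequence $\eta\to0$, converge to a minimizer of $\Phi$. Since $D_{uv}$ is continuous in $\lambda$, it suffices to prove~\eqref{eq:pair} for a minimizer $\lambda$ of $\Phi_\eta$, with $4t+4\eta$ in place of $4t$.

Let $M$ be an optimal matching for $(c,\lambda+\xi)$, chosen by a fixed rule. Almost surely, all optimal matchings expose the same vertices. Let $f\in\{0,1\}^V$ indicate them. The derivative of $\Phi_\eta$ in $\lambda_v$ is $\E f_v-a_v$, and hence $\E f_v\ge a_v$.

Fix $t$, and call $e$ \emph{heavy} if $c_e>t$ and \emph{light} otherwise. We generate $c_e$ from two independent variables: $h_e$, distributed as $c_e\mathbf 1[c_e>t]$, and a light value that is used when $h_e=0$. Put $\bar f=\E[f\mid h]$.

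\begin{Claim}\label{cl:cov}
$\sum_{u,v\in V}|\Cov(\bar f_u,\bar f_v)|\le8\,\E\nu_t(c)$.
\end{Claim}
\begin{proof}
Resample $h_e$ and keep everything else, obtaining $M'$ and $f'$. Consider a component of $M\triangle M'$ that avoids $e$. Switching it changes the scores of $M$ and $M'$ by opposite amounts, so it preserves optimality. It therefore preserves the exposed set and must be a cycle. Thus $\|f-f'\|_1\le2$.

If the two values of $c_e$ differ, the larger one is heavy. If the matching for the larger value avoids $e$, it is optimal for both values, and $f=f'$. Hence $\E\|f-f'\|_1\le4\Pr[e\in M,\ e\text{ heavy}]$.

Reveal the entries of $h$ one at a time. The martingale difference $d_e$ of $\bar f$ at $e$ is a conditional expectation of $f-f'$. Martingale differences are orthogonal, so
\[
\sum_{u,v}|\Cov(\bar f_u,\bar f_v)|\le\sum_e\E\|d_e\|_1^2\le8\sum_e\Pr[e\in M,\ e\text{ heavy}]\le8\,\E\nu_t(c).\qedhere
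\]
\end{proof}

Given $h$, draw three conditionally independent copies $c^0,c^1,c^2$ of $c$ and independent copies $\xi^1,\xi^2$ of $\xi$. Let $M_0$ be optimal for $(c^0,\lambda)$, and let $M_i$ be optimal for $(c^i,\lambda+\xi^i)$ for $i=1,2$. Write $\bar M_i$ for the heavy edges of $M_i$. If $M_i$ exposes $u$, let $L_i(u)$ be the component of $u$ in $(V,\bar M_0\triangle\bar M_i)$. This is a path starting at $u$, possibly with no edges.

\begin{Claim}\label{cl:path}
If $M_1$ exposes $u$, $M_2$ exposes $v$, and $L_1(u)$ and $L_2(v)$ are vertex-disjoint, then $D_{uv}(c^0,\lambda)\le4t+4\eta$.
\end{Claim}
\begin{proof}
The \emph{reduced weight} of an edge is its weight minus the $\lambda$-prices of its ends. A score under $\lambda$ equals $\lambda(V)$ plus the reduced weight of the matching. Light edges have reduced weight at most $t$. Heavy edges have the same reduced weight $\hat c_e$ in all three copies.

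Switch $L=L_1(u)$ in $M_1$. This gives a matching after we delete at most one light edge at the far end of $L$. At most two vertices become newly covered, so the optimality of $M_1$ yields
\[
\hat c(L\cap M_0)-\hat c(L\cap M_1)\le t+2\eta .
\]
The same holds for $L_2(v)$ and $M_2$. Now switch both paths in $M_0$ and delete the light edges of $M_0$ that touch them. There is at most one such edge per path: it is at the far end, or at the only vertex if the path has no edges. The result is a matching that exposes $u$ and $v$. Its score is at least $H(c^0,\lambda)-2(t+2\eta)-2t$.
\end{proof}

Call an ordered pair $u\ne v$ a \emph{conflict} if $M_1$ exposes $u$, $M_2$ exposes $v$, and the two paths meet. A common vertex is covered by $\bar M_0\cup\bar M_1\cup\bar M_2$, and there are at most $6\nu_t(c)$ such vertices. Each lies in one component of each symmetric difference, so it accounts for at most two choices of $u$ and two of $v$. Hence there are at most $24\nu_t(c)$ conflicts. By conditional independence and Claim~\ref{cl:path},
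\begin{align*}
\Pr[D_{uv}\le4t+4\eta]&\ge\E[\bar f_u\bar f_v]-\Pr[(u,v)\text{ is a conflict}]\\
&\ge a_ua_v-|\Cov(\bar f_u,\bar f_v)|-\Pr[(u,v)\text{ is a conflict}].
\end{align*}
The errors sum to at most $32\,\E\nu_t(c)$ over ordered pairs, which gives~\eqref{eq:pair}.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:matching}}

For $s\in[0,1]$, define
\[
a_v(s)=\epsilon+(1-s)r_v,\qquad\rho(s)=\frac{\tau}{\epsilon(1-s+s\epsilon)}.
\]
We have $a_v(s)\ge\epsilon$ and $a_v(s)\ge(1-s+s\epsilon)(\epsilon+r_v)$. Therefore
\begin{align}\label{eq:rate}
\pi_{uv}\,\rho(s)\,a_u(s)a_v(s)\ge x_{uv}\quad(uv\in N),\qquad\int_0^1\rho=\frac{\tau\ln(1/\epsilon)}{\epsilon(1-\epsilon)}\le\min\Big\{p,\frac\epsilon{128}\Big\}.
\end{align}
Let $c(s)$ equal $\tilde c$ on $E\setminus N$. On $e\in N$, it starts at $0$ and jumps to $w_e$ at the first ring of an independent Poisson clock of rate $\pi_e\rho(s)$. The jump occurs by time $1$ with probability at most $\pi_ep$. So if Line~\ref{line:trim} is omitted, $\underline c$ stochastically dominates $c(1)$. Put $Y=\E\,\opt(c(1))$, which is at most $\E\tilde\mu$, and
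\[
\Phi_s(\lambda)=\E H(c(s),\lambda)-a(s)^\top\lambda,\qquad F(s)=\min_{\lambda\ge0}\Phi_s(\lambda).
\]

\begin{Claim}
$F(1)\le Y$ and $F(0)\ge(1-2\epsilon)\,\E\,\tilde c(M^*\setminus N)$.
\end{Claim}
\begin{proof}
For the first inequality, take $\lambda=0$. For the second, bound $H$ from below by $1-2\epsilon$ times the score of $M^*\setminus N$ plus $2\epsilon$ times the score of the empty matching. The expected coefficient of $\lambda_v$ is then at least $2\epsilon+(1-2\epsilon)\sum_{e\in N,\,e\ni v}q_e\ge a_v(0)$.
\end{proof}

\begin{Claim}
$F$ is Lipschitz, and $F'(s)\ge\sum_{e\in N}x_ew_e-128\rho(s)Y$ for almost all $s$.
\end{Claim}
\begin{proof}
All minimizers lie in a fixed compact set, on which $\Phi_s(\lambda)$ has a bounded derivative in $s$. Thus $F$ is Lipschitz. Let $F$ be differentiable at $s\in(0,1)$, and let $\lambda$ be the minimizer given by Lemma~\ref{lem:pair} for $c(s)$ and $a(s)$. The function $s'\mapsto\Phi_{s'}(\lambda)$ touches $F$ from above at $s$, so
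\[
F'(s)=\sum_{e\in N}\pi_e\rho(s)\,\E G_e+\sum_{uv\in N}x_{uv}(\lambda_u+\lambda_v),
\]
where $G_e$ is the increase of $H(c(s),\lambda)$ when the weight of $e$ is set to $w_e$.

For $e=uv$, put $\hat w_e=(w_e-\lambda_u-\lambda_v)_+$. We can add $e$ to the best matching that exposes $u$ and $v$, so
\[
G_e\ge(\hat w_e-D_{uv})_+=4\int_0^{\hat w_e/4}\mathbf 1[D_{uv}\le4t]\,dt .
\]
Let $\kappa_e(t)$ be the summand of~\eqref{eq:pair} for $\{u,v\}$. Then $\E G_e\ge\hat w_ea_u(s)a_v(s)-4\int_0^\infty\kappa_e(t)dt$. The graph is simple, so~\eqref{eq:pair} and~\eqref{eq:nu} give $\sum_e\int_0^\infty\kappa_e(t)dt\le32Y$. The claim follows from~\eqref{eq:rate} and $\pi_e\le1$.
\end{proof}

Integrating over $s$ and using~\eqref{eq:rate}, we obtain
\begin{align}\label{eq:Y}
(1+\epsilon)Y\ge(1-2\epsilon)\,\E\,\tilde c(M^*\setminus N)+\sum_{e\in N}x_ew_e\ge(1-2\epsilon)\E\tilde\mu .
\end{align}
It remains to account for Line~\ref{line:trim}. At most $1/\tau$ edges are sampled at a vertex in expectation. By the Chernoff bound, a sampled edge is therefore cancelled with probability at most $2\cdot2^{-6/\tau}$. Also, $\pi_e\le x_e/(\tau\epsilon)$, and~\eqref{eq:Y} gives $\sum_{e\in N}x_ew_e\le2\E\tilde\mu$. Since $\tau\le\epsilon^2$, the expected loss is at most $4\cdot2^{-6/\tau}\E\tilde\mu/(\tau\epsilon)\le\epsilon\,\E\tilde\mu$. Hence $\E\,\opt(\underline c)\ge(1-4\epsilon)\E\tilde\mu$. \qed

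\begin{remark}
The lower bound $\Omega(1/(\epsilon p))$ of~\cite{Beh} is easy to verify in the present model. Attach a pendant edge to each vertex of a large clique $K_n$. Clique edges have value $1$ with probability $p$, pendant edges have value $1$ with probability $1-8\epsilon\ge p$, and the values are $0$ otherwise. Then $\E\tilde\mu=(1-4\epsilon-o(1))n$. With $T$ non-adaptive queries per vertex, the expected value is at most $(1-8\epsilon)n+(8\epsilon)^2pTn/2$.
\end{remark}

\section{Matroid Intersection without Adaptivity}\label{sec:mi}

Let $P=P_1\cap P_2$ be the intersection of two matroid independence polytopes, which is integral. We assume that $c_j^-=0$ and $\tilde c_j\in\{0,w_j\}$, where $w_j=c_j^+>0$. Let $R=\{j:\tilde c_j=w_j\}$, and suppose that the probabilities $p_j=\Pr[j\in R]\ge p$ are known.

\begin{theorem}\label{thm:mi}
For every $\epsilon\in(0,1/2]$, there is a non-adaptive strategy with $\E\,\opt(\underline c)\ge(1-\epsilon)\E\tilde\mu$ and degree $(2/p)^{O(W^2/\epsilon^3)}$, where $W=\min\{\max_jw_j/\min_jw_j,\ (1/\epsilon)^{O(1/\epsilon)}\}$.
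\end{theorem}

We prove ratio $1-O(\epsilon)$ for small $\epsilon$, and we make no claim about running time. For a random variable $X\ge0$, let $\Ent(X)=\E[X\ln X]-\E X\ln\E X$. We use the following facts~\cite[Chapter~4]{BLM}.
\begin{itemize}
\item $\Ent(X)\le\E[X\ln(X/b)-X+b]$ for every constant $b>0$.
\item If $X$ is a function of independent variables, then $\Ent(X)\le\sum_i\E\,\Ent_i(X)$, where $\Ent_i$ is taken over the $i$-th variable with the others fixed.
\end{itemize}
For nonnegative vectors, put $\KL(u\|q)=\sum_j(u_j\ln(u_j/q_j)-u_j+q_j)\ge0$. Let $\Lambda=1+\ln(1/p)$.

\subsection{Solutions of Small Entropy}

\begin{lemma}\label{lem:greedy}
Let $z$ and $z'$ maximize $y^\top x$ and $y'^\top x$, respectively, over a matroid independence polytope, where $y,y'\in\R^m$. If $\alpha\ge0$ and $S=\{j:y'_j-y_j>\alpha\}$, then $z'(S)\ge z(S)$.
\end{lemma}
\begin{proof}
We may assume that $z$ and $z'$ are vertices. Increase $\alpha$ slightly and perturb $y$ and $y'$, keeping $S$, so that $z$ and $z'$ are the unique maximizers and no ties occur below. Change $y$ into $y'-\alpha\mathbf 1$ one coordinate at a time. Raising $j\in S$ either leaves the greedy solution unchanged, or inserts $j$ and removes at most one element. Lowering $j\notin S$ either leaves it unchanged, or removes $j$ and inserts at most one element. Neither step reduces the number of chosen elements of $S$. Finally, adding $\alpha\mathbf 1$ only enlarges the greedy solution.
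\end{proof}

In the rest of this subsection, the weights are scaled to lie in $[1/W,1]$. We soften the two constraints as follows. For $s=1,2$, let $\phi_s(y)=\max_{z\in P_s}y^\top z$, and define
\[
\Psi_s(y)=\phi_s(y)+\epsilon\int_0^2\phi_s(y-\sigma\mathbf 1)\,d\sigma,\qquad U(u)=w^\top u-\sum_{s=1}^2\sup_{y}\big(y^\top u-\Psi_s(y)\big).
\]
Then $U(u)\le w^\top u$, with equality for $u\in P$.

\begin{lemma}\label{lem:reg}
Let $q\in(1+2\epsilon)P$ and $0<\eta\le\epsilon/(4\Lambda)$. For each set $R$ there is a vector $x=x(R)\in(1+2\epsilon)P$, supported on $R$, such that:
\begin{enumerate}
\item[(a)] $U(x)\ge U(u)-\eta\,\KL(u\|q)$ for all $u\ge0$ supported on $R\cap\mathrm{supp}(q)$;
\item[(b)] $\sum_j\Ent(x_j)\le11\sqrt{\Lambda/(\epsilon\eta)}\;\E|x|$.
\end{enumerate}
\end{lemma}
\begin{proof}
Choose $y^1,y^2\in\R^m$ to minimize
\[
\Psi_1(y^1)+\Psi_2(y^2)+\eta|x|,\qquad\text{where }\ x_j=\mathbf 1[j\in R]\;q_j\exp\big((w_j-y^1_j-y^2_j)/\eta\big).
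\]
A minimizer with $y^1,y^2\ge0$ exists, because taking positive parts does not increase the objective, and the objective is coercive on the nonnegative orthant. By optimality, $x$ is a subgradient of $\Psi_s$ at $y^s$ for both $s$. That is,
\begin{align}\label{eq:slices}
x=z+\epsilon\int_0^2z^\sigma d\sigma,
\end{align}
where $z$ and $z^\sigma$ are maximizers over $P_s$ for the objectives $y^s$ and $y^s-\sigma\mathbf 1$. In particular, $x\in(1+2\epsilon)P$. The suprema in $U(x)$ are attained at $y^1$ and $y^2$, so
\[
U(u)-U(x)\le(w-y^1-y^2)^\top(u-x)=\eta\sum_{j:\,x_j>0}(u_j-x_j)\ln\frac{x_j}{q_j}\le\eta\,\KL(u\|q),
\]
where the last step uses the convexity of $\KL(\cdot\|q)$. This proves (a).

All prices are at most $3/2$. To see this, let $t>0$ be the largest entry of $y^s$, attained on a set $S$ of rank $r$ in the $s$-th matroid. Then $r=z(S)\le x(S)\le(1+2\epsilon)r\exp((1-t)/\eta)$.

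For (b), fix $i\in R$. Let primes refer to $R\setminus\{i\}$, and put $\Delta^s=y'^s-y^s$. Define $S^s_\alpha=\{j:\Delta_j^s>\alpha\}$ and $T^s_\alpha=\{j:\Delta^s_j<-\alpha\}$.

\begin{Claim}\label{cl:mono}
For $0\le\alpha\le1/2$, we have $(x'-x)(S^s_\alpha)\ge\frac{\epsilon\alpha}2x(S^s_\alpha)$ and $(x-x')(T^s_\alpha)\ge\frac{\epsilon\alpha}2x'(T^s_\alpha)$.
\end{Claim}
\begin{proof}
The two statements are symmetric, so let $S=S^s_\alpha$. Decompose $x$ and $x'$ as in~\eqref{eq:slices}. Lemma~\ref{lem:greedy} gives $z'(S)\ge z(S)$, and $z'^{\sigma+\alpha}(S)\ge z^\sigma(S)$ for $\sigma\le2-\alpha$. For larger $\sigma$, we have $z^\sigma=0$ by the price bound. Hence $(x'-x)(S)\ge\epsilon\int_0^\alpha z'^\sigma(S)\,d\sigma$.

For $\sigma\le\alpha$, the lemma also shows that $z'^\sigma(S)$ is at least $z(S)$ and at least $z^{\sigma_0}(S)$ for every $\sigma_0\in[0,2]$. So $z'^\sigma(S)\ge x(S)/(1+2\epsilon)\ge x(S)/2$.
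\end{proof}

Let $\beta=\sqrt{\Lambda\eta/\epsilon}\le1/2$, and let $\psi$ truncate a real number to $[-\beta,\beta]$. Put $B=\sum_s(x(S^s_\beta)+x'(T^s_\beta))$. Integrating Claim~\ref{cl:mono} over $\alpha\in[0,\beta]$ gives
\[
\sum_j(x'_j-x_j)\big(\psi(\Delta^1_j)+\psi(\Delta^2_j)\big)\ge\epsilon\beta^2B/4.
\]
The term $j=i$ is at most $2\beta x_i$. For $j\ne i$, either $x_j=x'_j=0$ or $\Delta^1_j+\Delta^2_j=\eta\ln(x_j/x'_j)$. Since $\psi$ is odd and nondecreasing, these terms are nonpositive. Thus
\begin{align}\label{eq:energy}
\sum_{j\ne i}|x_j-x'_j|\,\big|\psi(\Delta^1_j)+\psi(\Delta^2_j)\big|+\epsilon\beta^2B/4\le2\beta x_i.
\end{align}

A variable that equals $a$ with probability $p_i$ and $b$ otherwise has entropy at most
\begin{align}\label{eq:two}
p_i\min\{(a-b)\ln(a/b),\ \Lambda\max\{a,b\}\}.
\end{align}
Indeed, its entropy is at most $p_i(a\ln(a/b)-a+b)$. This gives the first bound, and also the second when $a\le b$. When $a>b$, the mean is at least $\max\{b,p_ia\}$, so the entropy is at most $p_ia\ln(1/p_i)$.

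Consider $j\ne i$ with $x_j>x'_j$, so that $\Delta^1_j+\Delta^2_j>0$. If neither summand exceeds $\beta$, then neither is truncated, and we use the first bound in~\eqref{eq:two}. Otherwise $x_j$ is counted in $B$, and we use the second. The case $x_j<x'_j$ is symmetric, and for $j=i$ we use the second bound. By~\eqref{eq:energy},
\[
\sum_j\Ent_i(x_j)\le p_i\Big(\frac{2\beta x_i}\eta+\Lambda\Big(\frac{8x_i}{\epsilon\beta}+x_i\Big)\Big)\le11\sqrt{\frac\Lambda{\epsilon\eta}}\;p_ix_i .
\]
Here $x_i$ is evaluated with $i$ present, so the expectation of $p_ix_i$ over the other elements is $\E[x_i(R)]$. Subadditivity of entropy gives (b).
\end{proof}

\begin{lemma}\label{lem:dense}
There are vectors $x=x(R)\in P$, supported on $R$, and $K=(2/p)^{O(W^2/\epsilon^3)}$ such that
\[
\E\,w^\top x\ge(1-3\epsilon)\E\tilde\mu,\qquad\sum_jw_j\,\E\big[x_j\mathbf 1[x_j>K\,\E x_j]\big]\le\epsilon\,\E\,w^\top x.
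\]
\end{lemma}
\begin{proof}
Let $\eta=\gamma\epsilon^3/(\Lambda W^2)$ for a small absolute constant $\gamma$, and let $\eta_t=2^{t-h}\eta$ for $t=1,\dots,h$. Start with an omniscient optimal solution $x^0(R)$. Obtain $x^t$ from Lemma~\ref{lem:reg} with parameter $\eta_t$ and $q=\E x^{t-1}$. By (a),
\[
\E U(x^t)\ge\E U(x^{t-1})-\eta_t\sum_j\Ent(x^{t-1}_j).
\]
The loss for $t=1$ tends to zero as $h\to\infty$. For the other steps, use (b) and $\E|x^{t-1}|\le2W\,\E\tilde\mu$. These losses are bounded by a geometric series with sum $O(W\sqrt{\Lambda\eta/\epsilon})\,\E\tilde\mu$. So $\E\,w^\top x^h\ge(1-\epsilon)\E\tilde\mu$ for small $\gamma$ and large $h$.

Take $x=x^h/(1+2\epsilon)$. By (b), $\sum_j\Ent(x_j)=O(\Lambda W/\epsilon^2)\,\E|x|$. Every $X\ge0$ satisfies $X\ln(X/\E X)\ge-\E X$, and hence
\[
\E\big[X\mathbf 1[X>K\,\E X]\big]\le(\Ent(X)+\E X)/\ln K .
\]
Since $w_j\le1$ and $|x|\le Ww^\top x$, some $K$ with $\ln K=O(\Lambda W^2/\epsilon^3)$ suffices.
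\end{proof}

\subsection{Proof of Theorem~\ref{thm:mi}}

\begin{Claim}
There are $q\in P$, $K=(2/p)^{O(W^2/\epsilon^3)}$, and vectors $\hat x(R)\in P$, supported on $R$, such that $\hat x(R)\le2Kq$ and $\E\,w^\top\hat x\ge(1-O(\epsilon))\E\tilde\mu$.
\end{Claim}
\begin{proof}
If $W$ is the actual weight ratio, take $x$ from Lemma~\ref{lem:dense}, put $q=\E x$, and set the entries above $Kq_j$ to zero.

Otherwise, classify the elements by $\lfloor\log_{1/\epsilon}w_j\rfloor$, and discard the residue class modulo $\lceil1/\epsilon\rceil$ that contributes least to $\E\tilde\mu$. This loses at most $\epsilon\,\E\tilde\mu$. The remaining elements form groups of weight ratio at most $(1/\epsilon)^{\lceil1/\epsilon\rceil}$, separated by gaps of ratio at least $1/\epsilon$. Apply Lemma~\ref{lem:dense} to each group, obtaining $z^1,z^2,\dots$ from the heaviest group down. Their sum $z$ satisfies $\E\,w^\top z\ge(1-4\epsilon)\E\tilde\mu$.

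Fix a matroid $s$, and add the vectors $z^1,z^2,\dots$ in turn, keeping a maximal part of each while staying in $P_s$. All maximal vectors of $P_s$ below a given vector have the same sum, and $z^g\in P_s$. So the mass lost from $z^g$ is at most $\sum_{g'<g}|z^{g'}|$. Because of the gaps, the total weight lost is at most $(\epsilon+\epsilon^2+\cdots)w^\top z\le2\epsilon w^\top z$. The coordinatewise minimum of the results for $s=1,2$ is a vector $x\in P$ with $x\le z$ and $w^\top x\ge(1-4\epsilon)w^\top z$.

Put $q=\E x$. Obtain $\hat x$ from $x$ by setting to zero the entries with $z_j>K\,\E z_j$ or $q_j<\E z_j/2$. The first kind costs at most $\epsilon\,\E\,w^\top z$ in expectation. The second costs at most $\E\,w^\top(z-x)\le4\epsilon\,\E\,w^\top z$.
\end{proof}

Let $\Gamma$ be as in Lemma~\ref{lem:learn} for $k=2$, and let $S=\lceil(2\Gamma+4\ln(4/\epsilon))/(\epsilon p)\rceil$. The strategy queries each $j$ independently with probability $\min\{1,2KSq_j\}$. Its degree is $2KS=(2/p)^{O(W^2/\epsilon^3)}$.

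Condition on $R$. The query set stochastically contains the union of $S$ independent samples, each of which includes $j$ with probability $\hat x_j$. Regard these inclusions as trials with mass $\hat x_j$ and weight $w_j/w_{\max}$, where $w_{\max}=\max_jw_j$. Apply Lemma~\ref{lem:learn} with success parameter $1$, with $\delta=\epsilon$, and with a witness for $\underline c/w_{\max}$. With probability at least $1-\epsilon$,
\[
S\,w^\top\hat x\le S\,\opt(\underline c)+2\epsilon S\,w^\top\hat x+2\Gamma\,\opt(\underline c)+4w_{\max}\ln(4/\epsilon).
\]
On this event, $(1+\epsilon)\opt(\underline c)\ge(1-2\epsilon)w^\top\hat x-\epsilon pw_{\max}$. Since $pw_{\max}\le\E\tilde\mu$, averaging over $R$ gives $\E\,\opt(\underline c)\ge(1-O(\epsilon))\E\tilde\mu$. \qed

\begin{thebibliography}{99}

\bibitem{AKL} S.~Assadi, S.~Khanna, and Y.~Li. The stochastic matching problem with (very) few queries. In \emph{EC}, 2016.

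\bibitem{ABGR} A.~Azarmehr, S.~Behnezhad, A.~Ghafari, and R.~Rubinfeld. Stochastic matching via in-n-out local computation algorithms. In \emph{STOC}, 2025.

\bibitem{Beh} S.~Behnezhad. Stochastic matching with polynomial degree. arXiv:2611.03367, 2026.

\bibitem{BD} S.~Behnezhad and M.~Derakhshan. Stochastic weighted matching: $(1-\epsilon)$ approximation. In \emph{FOCS}, 2020.

\bibitem{BDH} S.~Behnezhad, M.~Derakhshan, and M.~Hajiaghayi. Stochastic matching with few queries: $(1-\epsilon)$ approximation. In \emph{STOC}, 2020.

\bibitem{BFHR} S.~Behnezhad, A.~Farhadi, M.~Hajiaghayi, and N.~Reyhani. Stochastic matching with few queries: new algorithms and tools. In \emph{SODA}, 2019.

\bibitem{BR} S.~Behnezhad and N.~Reyhani. Almost optimal stochastic weighted matching with few queries. In \emph{EC}, 2018.

\bibitem{BPS} S.~Ben-David, D.~P\'al, and S.~Shalev-Shwartz. Agnostic online learning. In \emph{COLT}, 2009.

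\bibitem{Bla} R.~E. Blahut. Computation of channel capacity and rate-distortion functions. \emph{IEEE Transactions on Information Theory}, 18:460--473, 1972.

\bibitem{Blum} A.~Blum, J.~P. Dickerson, N.~Haghtalab, A.~D. Procaccia, T.~Sandholm, and A.~Sharma. Ignorance is almost bliss: near-optimal stochastic matching with few queries. In \emph{EC}, 2015.

\bibitem{BLM} S.~Boucheron, G.~Lugosi, and P.~Massart. \emph{Concentration Inequalities}. Oxford University Press, 2013.

\bibitem{CM} W.~H. Cunningham and A.~B. Marsh. A primal algorithm for optimum matching. In \emph{Polyhedral Combinatorics}, pages 50--72. Springer, 1978.

\bibitem{DS} M.~Derakhshan and M.~Saneian. Query efficient weighted stochastic matching. In \emph{ICALP}, 2025.

\bibitem{DKP} S.~Dughmi, Y.~H. Kalayci, and N.~Patel. On sparsification of stochastic packing problems. In \emph{ICALP}, 2023.

\bibitem{GT} F.~Guerra and F.~L. Toninelli. The thermodynamic limit in mean field spin glass models. \emph{Communications in Mathematical Physics}, 230:71--79, 2002.

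\bibitem{GP} M.~Gupta and R.~Peng. Fully dynamic $(1+\epsilon)$-approximate matchings. In \emph{FOCS}, 2013.

\bibitem{KY} S.~Kumabe and Y.~Yoshida. Lipschitz continuous algorithms for graph problems. In \emph{FOCS}, 2023.

\bibitem{Lit} N.~Littlestone. Learning quickly when irrelevant attributes abound: a new linear-threshold algorithm. \emph{Machine Learning}, 2:285--318, 1988.

\bibitem{MY} T.~Maehara and Y.~Yamaguchi. Stochastic packing integer programs with few queries. \emph{Mathematical Programming}, 182:141--174, 2020. arXiv:1707.04020.

\bibitem{MY2} T.~Maehara and Y.~Yamaguchi. Stochastic monotone submodular maximization with queries. arXiv:1907.04083, 2019.

\end{thebibliography}

\end{document}
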